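\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{cleveref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\Z}{\mathscr{Z}}
\newcommand{\Hil}{\mathscr{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

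\title{Quandles with the Same Knot Colorings and the Independence of Quantum Knot Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when two finite quandles have the same number of colorings on every knot. For faithful connected quandles this happens exactly when the Drinfeld centers of their inner automorphism groups are braided equivalent, by an equivalence that matches the two quandles. This follows from a general theorem: the framed knot invariants attached to simple generators of unitary modular categories are linearly independent, so each of them determines its category. As an application we classify connected Alexander quandles by their coloring numbers, and find that a conjecture of Clark, Elhamdadi, Saito and Yeatman is false.
\end{abstract}

\section{Introduction}

Every finite quandle $Q$ gives an invariant of oriented knots, the number $\col_Q(K)$ of $Q$-colorings of $K$. Our goal in this paper is to find out how much of $Q$ this invariant remembers: for which $Q$ and $R$ is $\col_Q(K)=\col_R(K)$ for all knots $K$?

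Clark, Elhamdadi, Saito and Yeatman \cite{CESY} studied this question by computer, for connected quandles of order at most $35$ and prime knots with at most $12$ crossings. They proved that a simple quandle of prime power order has the same coloring numbers as its dual, and conjectured the same for all Alexander quandles.

We give a complete answer. The vector space $\CC Q$ is an object of the Drinfeld center $\Z(\Inn Q)$ of the inner automorphism group of $Q$. In the basic case the answer reads:

\begin{theorem}[\Cref{Thm: faithful}]\label{Thm: intro}
Let $Q$ be a faithful connected finite quandle and let $R$ be any finite quandle. The following are equivalent:
\begin{enumerate}
\item $\col_Q(K)=\col_R(K)$ for all knots $K$.
\item $\col_Q(L)=\col_R(L)$ for all links $L$.
\item Some braided equivalence $\Z(\Inn Q)\to\Z(\Inn R)$ carries $\CC Q$ to $\CC R$.
\end{enumerate}
\end{theorem}

For arbitrary finite quandles, $\CC Q$ breaks up into finitely many \emph{constituents}, and two quandles agree on knots iff their constituents agree (\Cref{Thm: quandles}). We deduce that a conjugacy class in a finite non-abelian simple group is determined, as a quandle, by its knot colorings. We also obtain an Alexander quandle of order $125$ that is distinguished from its dual.

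Behind these results lies a statement about Reshetikhin--Turaev invariants $J_X$ in general.

\begin{theorem}[a case of \Cref{Thm: independence}]
Let $\C_1,\dots,\C_k$ be unitary modular categories, with $\C_i$ generated by a simple object $X_i$. If the pairs $(\C_i,X_i)$ are pairwise inequivalent, then the invariants $J_{X_i}$ of framed knots are linearly independent.
\end{theorem}

Modular categories are not determined by their modular data \cite{MS}. This led to searches for particular links and knots that separate the known examples \cite{BDGRTW,DT}. The theorem shows that a unitary modular category with a simple generator is determined by knots alone, all colored by that one object.

The passage from links to categories is essentially the uniqueness of modularization, due to Brugui\`eres \cite{Br} and M\"uger \cite{M1}. The new step is the passage from knots to links. Link invariants amount to a character of the infinite braid group, a point of view that goes back to \cite{Jones} and is used in \cite{CL} to compare $R$-matrices. Knots, however, only see the braids whose permutation is a full cycle. We overcome this by showing that on $n$ strands a single crossing is exponentially close to a linear combination of \emph{pure} braids (\Cref{Prp: exponential}).

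\subsection{Contents of the Paper}

In section $2$ we recall what we need about braided categories and quandles, define constituents, and state the main results.

In section $3$ we study the algebras generated by pure braids, and approximate crossings by their elements.

In section $4$ we recover a category from its link invariant.

In section $5$ we prove the main results.

In section $6$ we make the criterion explicit for faithful quandles, for inner groups without abelian normal subgroups, and for Alexander quandles.

\section{From Knots and Quandles to Categories}

\subsection{Established facts about braided categories}

The facts in this subsection can be found in \cite{EGNO,Tu,M1,M2}. All knots and links are oriented and lie in $S^3$. We write $\sigma_1,\dots,\sigma_{n-1}$ for the generators of the braid group $B_n$, and $P_n$ for the pure braid group. The unions of these groups are $B_\infty$ and $P_\infty$.

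Let $\C$ be a unitary braided fusion category, with unitary braiding $c$. We denote the double braiding by
$$D_{U,V}=c_{V,U}\,c_{U,V}\in\End(U\otimes V).$$
The category $\C$ has a unique spherical structure in which all dimensions $d_U$ are positive. It gives a faithful positive trace $\Tr$ and a twist $\theta$, and both are preserved by braided equivalences. For simple $X$ the twist $\theta_X$ is a scalar of modulus $1$, and $\Tr(c_{X,X})=\theta_Xd_X$.

An object $X$ gives unitary representations $\rho_X\colon B_n\to\End(X^{\otimes n})$ and an invariant $J_X$ of framed links. Every framed link is the closure $\overline\beta$ of a braid with the blackboard framing, and
$$J_X(\overline\beta)=\Tr\rho_X(\beta).$$
On knots we have $J_{X\oplus Y}=J_X+J_Y$. If $X$ is simple, raising the framing of a knot by one multiplies $J_X$ by $\theta_X$.

An object $U$ \emph{centralizes} $V$ if $D_{U,V}=1$. It is \emph{transparent} if it centralizes every object. If $X$ generates $\C$, it is enough that $U$ centralizes $X$. The category is \emph{modular} if $\one$ is its only transparent simple object. We use two theorems of M\"uger.
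\begin{itemize}
\item \cite{M1} The transparent objects with trivial twist form a subcategory $\Rep(\Gamma)$, for a finite group $\Gamma$. There is a unitary braided functor from $\C$ to its de-equivariantization $\C_\Gamma$, which is a unitary braided fusion category of global dimension $\dim\C/|\Gamma|$.
\item \cite{M2} If $\C$ is modular and $\one$ is the only simple object centralizing $X$, then $X$ generates $\C$.
\end{itemize}

\subsection{Established facts about quandles}

\begin{definition}[\cite{Joyce}]
A \emph{quandle} is a set $Q$ with a permutation $\varphi_x$ of $Q$ for each $x\in Q$, such that
$$\varphi_x(x)=x\;,\qquad \varphi_{\varphi_x(y)}=\varphi_x\varphi_y\varphi_x^{-1}.$$
The group generated by all $\varphi_x$ is $\Inn Q$. The quandle is \emph{connected} if $\Inn Q$ is transitive on $Q$, and \emph{faithful} if $x\mapsto\varphi_x$ is injective. The \emph{dual} quandle $Q^*$ is the same set with the permutations $\varphi_x^{-1}$.
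\end{definition}

All our quandles are finite and nonempty. The rule $(x,y)\mapsto(\varphi_x(y),x)$ defines an action of $B_n$ on $Q^n$, and $\col_Q(\overline\beta)$ is the number of fixed points of $\beta$ \cite{FR}.

For a finite group $G$, the Drinfeld center $\Z(G)$ is the category of finite-dimensional $G$-graded representations $W=\bigoplus W_g$ with $hW_g=W_{hgh^{-1}}$. It is unitary and modular, of global dimension $|G|^2$. Its trace is the ordinary one, and for $w\in W_g$,
$$c(w\otimes w')=gw'\otimes w\;,\qquad\theta(w)=gw.$$
The objects concentrated in degree $1$ form the subcategory $\Rep(G)$.

Giving $x\in Q$ the degree $\varphi_x$ makes $\CC Q$ an object of $\Z(\Inn Q)$ with trivial twist. Its braid representation is the permutation representation on $Q^n$. Therefore, whatever the framing,
$$J_{\CC Q}(L)=\col_Q(L).$$

\begin{lemma}\label{Lma: quandle object}
The object $\CC Q$ generates $\Z(\Inn Q)$. It is simple iff $Q$ is faithful and connected.
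\end{lemma}
\begin{proof}
Suppose $W$ centralizes $\CC Q$, and let $0\ne w\in W_g$. For all $x\in Q$,
$$w\otimes x=D(w\otimes x)=\varphi_{g(x)}w\otimes g(x).$$
Hence $g=1$ and every $\varphi_x$ fixes $w$. So $W$ is a multiple of $\one$, and $\CC Q$ generates.

Each orbit in $Q$ spans a subobject, and $x\mapsto\varphi_x$ gives a surjective morphism $\CC Q\to\CC\varphi(Q)$. So if $\CC Q$ is simple, then $Q$ is connected and faithful. Conversely, in that case the homogeneous components of $\CC Q$ are lines that are permuted transitively, so $\CC Q$ is simple.
\end{proof}

\subsection{Primitive pairs}

\begin{definition}
A unitary braided fusion category is \emph{reduced} if $\one$ is its only transparent simple object with trivial twist. A \emph{primitive pair} $(\C,X)$ is a reduced category $\C$ with a simple object $X$ that generates it. Two pairs $(\C,X)$ and $(\C',X')$ are \emph{equivalent} if some braided equivalence $\C\to\C'$ carries $X$ to $X'$, up to isomorphism.
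\end{definition}

Modular categories are reduced. So a faithful connected quandle gives a primitive pair $(\Z(\Inn Q),\CC Q)$.

\begin{proposition}\label{Prp: constituents}
Let $V$ be an object of a unitary braided fusion category. Then there are primitive pairs $(\C_1,X_1),\dots,(\C_k,X_k)$ such that on framed knots
$$J_V=J_{X_1}+\dots+J_{X_k}.$$
If $V$ is nonzero and not simple, then $k\ge2$.
\end{proposition}
\begin{proof}
Decompose $V$ into simple summands. For each summand $X$, let $\C$ be the fusion subcategory that it generates. If $\C$ is reduced, record the pair $(\C,X)$. Otherwise repeat the procedure with the image of $X$ in $\C_\Gamma$, which has the same invariant as $X$. Each repetition at least halves the global dimension, so the procedure ends.
\end{proof}

\begin{definition}
The pairs produced in this proof, taken up to equivalence and with multiplicity, are the \emph{constituents} of $V$. The constituents of a quandle $Q$ are those of $\CC Q$.
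\end{definition}

We can now state the main results.

\begin{theorem}\label{Thm: independence}
Let $(\C_1,X_1),\dots,(\C_k,X_k)$ be pairwise inequivalent primitive pairs. Then $J_{X_1},\dots,J_{X_k}$ are linearly independent over $\CC$ as functions on framed knots.
\end{theorem}

\begin{theorem}\label{Thm: quandles}
Let $Q$ and $R$ be finite quandles.
\begin{enumerate}
\item $\col_Q=\col_R$ on all knots iff $Q$ and $R$ have the same constituents.
\item $\col_Q=\col_R$ on all links iff the pairs $(\Z(\Inn Q),\CC Q)$ and $(\Z(\Inn R),\CC R)$ are equivalent.
\end{enumerate}
\end{theorem}

\section{Braids, Traces and Algebras}

Throughout this section $(\C,X)$ is a primitive pair and $d=d_X$. We denote a braid and its image under $\rho_X$ by the same letter.

\subsection{The tower of algebras}

Let $M_n=\End(X^{\otimes n})$, a finite-dimensional $C^*$-algebra. We embed $M_n$ in $M_{n+1}$ by $y\mapsto y\otimes1$. The traces $\tau=d^{-n}\Tr$ are compatible with these embeddings. We write $\|y\|$ for the operator norm and put
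$$\|y\|_2=\tau(y^*y)^{1/2}.$$
A \emph{contraction} is an element with $\|y\|\le1$.

Let $\Hil$ be the completion of $\bigcup M_n$ in the norm $\|\cdot\|_2$. Since $\|ayb\|_2\le\|a\|\,\|y\|_2\,\|b\|$, left and right multiplications extend to $\Hil$. The same inequality shows that contractions $u_i,v_i$ satisfy
\begin{equation}\label{Eqn: telescope}
\|u_1\cdots u_r-v_1\cdots v_r\|_2\le\sum_i\|u_i-v_i\|_2.
\end{equation}

The \emph{shift} $s(y)=1_X\otimes y$ extends to an isometry of $\Hil$ into itself, and $s(\sigma_i)=\sigma_{i+1}$. Since $\Tr$ is multiplicative on tensor products,
\begin{equation}\label{Eqn: independence}
\tau(y\,s^n(z))=\tau(y)\tau(z)\qquad\text{for all }y\in M_n,\;z\in\Hil.
\end{equation}

Finally, let $N_n\subseteq M_n$ be the linear span of the pure braids. It is a $C^*$-subalgebra, and it is normalized by $B_n$.

\subsection{The commutant of the pure braids}

The computation in the next lemma is known in the theory of anyonic interferometry, where it describes the decoherence of charge lines \cite{BSS}.

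\begin{lemma}\label{Lma: gap}
There is a constant $\kappa$ such that for all $n\ge1$ and all $y\in M_n$,
$$\dist_2\big(y,\,s(M_{n-1})\big)\le\kappa\,\big\|\sigma_1^2\,s(y)\,\sigma_1^{-2}-s(y)\big\|_2.$$
\end{lemma}
\begin{proof}
The adjoint $s^*$ of the shift is $d^{-1}$ times the partial trace over the leftmost strand. Define a linear operator on $M_n$ by
$$\Phi(y)=s^*\big(\sigma_1^2\,s(y)\,\sigma_1^{-2}\big).$$
It does not increase $\|\cdot\|_2$. We diagonalize it.

Let $Y=X^{\otimes(n-1)}$. By duality, every $y\in\End(X\otimes Y)$ is a sum of elements
$$y'=(1_X\otimes g)(f\otimes1_Y)\;,\qquad f\colon X\to X\otimes U,\quad g\colon U\otimes Y\to Y,$$
where $U$ is a simple summand of $X^*\otimes X$. Write $Z$ for the copy of $X$ added by the shift. Then $\sigma_1^2s(y')\sigma_1^{-2}$ is obtained from $s(y')$ by replacing $1_Z\otimes f$ with
$$(D_{Z,X}\otimes1_U)(1_Z\otimes f)D_{Z,X}^{-1}=(D_{Z,X}\otimes1_U)\,D_{Z,X\otimes U}^{-1}\,(1_Z\otimes f).$$
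By the hexagon axioms,
$$(D_{Z,X}\otimes1_U)\,D_{Z,X\otimes U}^{-1}=(c_{X,Z}\otimes1_U)(1_X\otimes D_{Z,U}^{-1})(c_{X,Z}^{-1}\otimes1_U).$$
By naturality of the braiding, the partial trace of the right side over $Z$ is $1_X$ tensored with the partial trace of $D_{Z,U}^{-1}$. The latter is a scalar. Therefore
$$\Phi(y')=m_U\,y'\;,\qquad m_U=\frac{\Tr(D_{X,U}^{-1})}{d\,d_U}.$$

Suppose $m_U=1$. As $D_{X,U}$ is unitary, this forces $D_{X,U}=1$, so $U$ is transparent. Then the twist of $X\otimes U$ is the scalar $\theta_X\theta_U$. Since $X$ is a summand of $X\otimes U$, we get $\theta_U=1$. But $\C$ is reduced, so $U\cong\one$. In that case $f$ is a scalar, because $X$ is simple, and $y'\in s(M_{n-1})$.

Choose a polynomial $q$ with $q(m_U)=(1-m_U)^{-1}$ for the finitely many $U\not\cong\one$ that occur. It does not depend on $n$. By the above,
$$y-q(\Phi)(y-\Phi y)\in s(M_{n-1}).$$
Since $\Phi y-y=s^*\big(\sigma_1^2s(y)\sigma_1^{-2}-s(y)\big)$, we may take for $\kappa$ the sum of the absolute values of the coefficients of $q$.
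\end{proof}

\begin{proposition}\label{Prp: commutant}
If $\eta\in\Hil$ commutes with every pure braid, then $\eta$ is a scalar.
\end{proposition}
\begin{proof}
Let $\varepsilon>0$, and choose $n$ and $y\in M_n$ with $\|\eta-y\|_2<\varepsilon$. The braid $b=\sigma_1\cdots\sigma_n$ acts as $c_{X^{\otimes n},X}$, so $byb^{-1}=s(y)$. The braid $w=b^{-1}\sigma_1^2b$ is pure, so it commutes with $\eta$. Hence
$$\|\sigma_1^2s(y)\sigma_1^{-2}-s(y)\|_2=\|wyw^{-1}-y\|_2\le2\varepsilon.$$
By \Cref{Lma: gap}, $\eta$ is within $(2\kappa+1)\varepsilon$ of the closed subspace $s(\Hil)$. As $\varepsilon$ is arbitrary, $\eta=s(\eta')$ for some $\eta'\in\Hil$.

The shift of a pure braid is pure, so $\eta'$ also commutes with every pure braid. By induction $\eta\in s^n(\Hil)$ for all $n$. Now \eqref{Eqn: independence} shows that $\eta-\tau(\eta)$ is orthogonal to every $M_n$, so it is zero.
\end{proof}

\subsection{From pure braids to crossings}

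Put $\sigma=\sigma_1$. For $n\ge2$ let $E_n$ be the orthogonal projection of $\Hil$ onto $N_n$. On $M_n$ it is the trace-preserving conditional expectation. In particular it is a map of $N_n$-bimodules, it commutes with $*$, and it sends contractions to contractions.

\begin{lemma}\label{Lma: limit}
$\|E_n(\sigma)-\sigma\|_2\to0$ as $n\to\infty$.
\end{lemma}
\begin{proof}
The spaces $N_n$ increase, so $E_n(\sigma)$ converges to some $\xi\in\Hil$. For $p\in P_n$ we have $\sigma p=(\sigma p\sigma^{-1})\sigma$, with $\sigma p\sigma^{-1}\in P_n$. Applying $E_n$ shows that $\sigma^{-1}E_n(\sigma)$ commutes with $p$. So $\sigma^{-1}\xi$ commutes with $P_\infty$, and by \Cref{Prp: commutant}, $\xi$ is a scalar multiple of $\sigma$. The scalar is $1$ because
$$\tau(\xi)=\tau(\sigma)=\theta_X/d\neq0.$$
\end{proof}

To close $n$ strands into a knot we need $n-1$ crossings, and all of them must be approximated inside the same algebra $N_n$. So we need an error of size $o(1/n)$, which \Cref{Lma: limit} does not provide. We amplify it by a majority vote among many copies of one approximation. The concentration estimate follows the method of Ahlswede and Winter \cite{AW}. It uses the Golden--Thompson inequality $\tau(e^{A+B})\le\tau(e^Ae^B)$ for self-adjoint $A$ and $B$.

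\begin{proposition}\label{Prp: exponential}
There are $C,\gamma>0$ such that for all $1\le i<n$, some contraction $u\in N_n$ satisfies
$$\|u-\sigma_i\|_2\le Ce^{-\gamma n}.$$
\end{proposition}
\begin{proof}
The $\sigma_i$ are conjugate in $B_n$, which normalizes $N_n$. So we may take $i=1$.

For $m\ge3$ consider the contraction $z=\sigma^{-1}E_m(\sigma)\in M_m$. Conjugation by $\sigma$ preserves $N_m$ and $\tau$, so it commutes with $E_m$. Hence $E_m(\sigma)$ commutes with $\sigma$. Since $\sigma^2$ is pure,
$$z^*=E_m(\sigma^{-1})\,\sigma=E_m(\sigma)\,\sigma^{-2}\sigma=z.$$
Let $\bar z\in M_2$ be the normalized partial trace of $z$ over the last $\ell=m-2$ strands. It is a self-adjoint contraction, and $\|\bar z-1\|_2\le\|z-1\|_2$. The algebra $M_2$ is finite-dimensional, so by \Cref{Lma: limit} we may fix $m$ with
$$\bar z\ge\tfrac12.$$

Let $r=\lfloor(n-2)/\ell\rfloor$ and $Z=X^{\otimes\ell}$. We may assume $r\ge1$, by enlarging $C$. For $1\le j\le r$ put
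$$b_j=1_{X\otimes X}\otimes c_{Z,\,Z^{\otimes(j-1)}}\;,\qquad z_j=b_j\,z\,b_j^{-1}\in M_{2+j\ell}.$$
Thus $z_j$ is a copy of $z$ that uses the first two strands and the $j$-th block of $\ell$ further strands. The braid $b_j$ commutes with $\sigma$, so
$$\sigma z_j=b_jE_m(\sigma)b_j^{-1}\in N_n.$$
By naturality of the braiding, the normalized partial trace of $z_j$ over its last $\ell$ strands is $\bar z$. Therefore $x_j=z_j-\bar z$ is self-adjoint, has $\|x_j\|\le2$, and is orthogonal to $M_{2+(j-1)\ell}$.

Let $A_j=r\bar z+x_1+\dots+x_j\in M_{2+j\ell}$ and let $\lambda=1/16$. We have $e^{-\lambda x_j}\le1-\lambda x_j+4\lambda^2$. Together with the Golden--Thompson inequality and the orthogonality of $x_j$, this gives
$$\tau(e^{-\lambda A_j})\le\tau(e^{-\lambda A_{j-1}}e^{-\lambda x_j})\le(1+4\lambda^2)\,\tau(e^{-\lambda A_{j-1}}).$$
Put $S=A_r=z_1+\dots+z_r$. As $A_0\ge r/2$, we obtain
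$$\tau(e^{-\lambda S})\le e^{4\lambda^2r-\lambda r/2}=e^{-r/64}.$$
So the spectral projection of $S$ for $(-\infty,0]$ has trace at most $e^{-r/64}$.

The element $\sigma S$ lies in the finite-dimensional $C^*$-algebra $N_n$. Hence so does the partial isometry in its polar decomposition, which is $u=\sigma\,\sign(S)$. Finally,
$$\|\sigma-u\|_2^2=\tau\big((1-\sign S)^2\big)\le4e^{-r/64}.$$
\end{proof}

\begin{corollary}\label{Cor: cycle}
Let $\delta_n=\sigma_1\cdots\sigma_{n-1}$. There are contractions $v_n\in N_n$ with $\|v_n-\delta_n\|_2\to0$.
\end{corollary}
\begin{proof}
Multiply the elements given by \Cref{Prp: exponential} and use \eqref{Eqn: telescope}.
\end{proof}

For a primitive pair $(\C,X)$ we write $\tau_X=\tau\circ\rho_X$, a trace on $\CC[B_\infty]$.

\begin{proposition}\label{Prp: pure suffices}
Let $(\C,X)$ and $(\C',Y)$ be primitive pairs with $\theta_X=\theta_Y$. If $\tau_X=\tau_Y$ on $P_\infty$, then $J_X=J_Y$ on all framed links.
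\end{proposition}
\begin{proof}
For $a\in\CC[P_n]$ we have $\|\rho_X(a)\|_2=\|\rho_Y(a)\|_2$. So $\rho_X(a)\mapsto\rho_Y(a)$ is a well-defined $*$-isomorphism, and it preserves operator norms as well.

Fix $i$. By \Cref{Prp: exponential}, choose $a_k\in\CC[P_\infty]$ such that the $\rho_X(a_k)$ are contractions converging to $\rho_X(\sigma_i)$. Then the $\rho_Y(a_k)$ are contractions converging to a unit vector $\xi$.

For $p\in P_\infty$, the elements $a_kp-(\sigma_ip\sigma_i^{-1})a_k$ of $\CC[P_\infty]$ tend to zero under $\rho_X$, hence also under $\rho_Y$. So $\rho_Y(\sigma_i)^{-1}\xi$ commutes with $P_\infty$. By \Cref{Prp: commutant}, $\xi=\zeta\rho_Y(\sigma_i)$ with $|\zeta|=1$. Taking traces gives
$$\theta_X/d_X=\zeta\,\theta_Y/d_Y.$$
Therefore $\zeta=1$ and $d_X=d_Y$.

Thus one sequence of contractions approximates $\sigma_i$ in both representations. By taking adjoints and using \eqref{Eqn: telescope}, the same holds for every braid $\beta\in B_n$. Hence $\tau_X(\beta)=\tau_Y(\beta)$. Multiplying by $d_X^n=d_Y^n$ gives $J_X(\overline\beta)=J_Y(\overline\beta)$.
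\end{proof}

\section{From Links to Categories}

The next proposition is a form of the uniqueness of modularization \cite{Br,M1}. We give a proof, since the intermediate category may have infinitely many simple objects.

\begin{proposition}\label{Prp: reconstruction}
Let $\C$ and $\C'$ be reduced categories, generated by objects $X$ and $X'$ that need not be simple. If $J_X=J_{X'}$ on all framed links, then $(\C,X)$ and $(\C',X')$ are equivalent.
\end{proposition}
\begin{proof}
Consider the linearized category of framed tangles, with the $*$-operation given by reflection. The objects $X$ and $X'$ define $*$-functors from it to $\C$ and $\C'$. A linear combination $t$ of tangles dies in $\C$ iff $J_X$ vanishes on the closure of $t^*t$. So the two functors have the same kernel.

Let $\T$ be the quotient by this kernel, completed under direct sums and summands. Its endomorphism algebras are finite-dimensional $C^*$-algebras, so it is a semisimple unitary ribbon category. We have faithful ribbon functors
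$$F\colon\T\to\C\;,\qquad F'\colon\T\to\C',$$
which carry the generating object $T$ to $X$ and $X'$. Every object of $\C$ is a summand of some $F(U)$, and likewise for $\C'$.

Let $\E\subseteq\T$ consist of the transparent objects with trivial twist. If $U\in\E$, then $F(U)$ centralizes $X$ and has trivial twist. As $\C$ is reduced, $F(U)$ is a multiple of $\one$.

Conversely, let $U\in\T$ be simple with $\Hom(\one,FU)\ne0$. The twist of $U$ is a scalar, and so is the partial trace of $D_{U,T}$ over $T$. Evaluating them on the summand $\one$ of $FU$ shows that they equal $1$ and $d_T$. So the unitary $D_{U,T}$ has trace $d_Ud_T$, and is the identity. Hence $U\in\E$. Both statements hold for $F'$ as well.

Put $\omega(U)=\Hom(\one,FU)$ and $\omega'(U)=\Hom(\one,F'U)$. By the above, these functors vanish on the simple objects outside $\E$, and restrict to symmetric fiber functors on $\E$. The tensor isomorphisms between two fiber functors form a nonempty affine scheme \cite[Theorem 3.2]{DM}. Here its coordinate ring has countable dimension over $\CC$, so it has a $\CC$-point. We thus get an isomorphism $\omega\cong\omega'$ on all of $\T$, which is natural and respects the products $\omega(U)\otimes\omega(U')\to\omega(U\otimes U')$.

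By duality this gives linear isomorphisms
$$\Hom(FU,FU')=\omega(U'\otimes U^*)\cong\omega'(U'\otimes U^*)=\Hom(F'U,F'U').$$
In these terms, composition and tensor product of morphisms are both given by the product of $\omega$ followed by a morphism of $\T$. So the isomorphisms respect both operations. By naturality they carry $F(t)$ to $F'(t)$ for every morphism $t$ of $\T$, in particular for the braidings. Passing to summands, we get a braided equivalence $\C\to\C'$ that carries $X$ to $X'$.
\end{proof}

\section{Linear Independence on Knots}

\begin{proof}[Proof of \Cref{Thm: independence}]
Suppose that $\sum_i\alpha_iJ_{X_i}=0$ on all framed knots. Changing the framing by $j$ shows that $\sum_i\alpha_i\theta_{X_i}^jJ_{X_i}=0$ for every $j\in\ZZ$. So the terms with any one value of the twist sum to zero. Assume for contradiction that the relation is nontrivial. We may then assume that all the twists are equal, that all $\alpha_i\ne0$, and that $d_1$ is the largest of the dimensions $d_i=d_{X_i}$.

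Write $\tau_i=\tau_{X_i}$, and $\|\cdot\|_{2,i}$ for the associated seminorm. By Propositions \ref{Prp: pure suffices} and \ref{Prp: reconstruction}, the $\tau_i$ have distinct restrictions to $P_\infty$. So for some $m$ there are self-adjoint elements $h_2,\dots,h_k\in\CC[P_m]$ with
$$\tau_1(h_i)=0\;,\qquad\tau_i(h_i)=1.$$

For $n\ge m$, let $\widetilde N_n$ be the image of $\CC[P_n]$ in $\bigoplus_l\End(X_l^{\otimes n})$. It is a finite-dimensional $C^*$-algebra. Put $r=\lfloor n/m\rfloor$ and
$$H_{i,n}=\frac1r\sum_{j=0}^{r-1}s^{jm}(h_i)\in\widetilde N_n.$$
By \eqref{Eqn: independence} the summands are uncorrelated under each $\tau_l$, so
$$\|H_{i,n}-\tau_l(h_i)\|_{2,l}=O(r^{-1/2}).$$
The function $f(x)=\max(0,1-|x|)$ is Lipschitz, with $f(0)=1$ and $f(1)=0$. Therefore the contraction $g_n=f(H_{2,n})\cdots f(H_{k,n})\in\widetilde N_n$ satisfies
$$\|g_n-1\|_{2,1}\to0\;,\qquad\|g_n\|_{2,i}\to0\quad\text{for }i\ge2.$$

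Let $v_n$ be the contraction given by \Cref{Cor: cycle} for $X_1$. It lies in a quotient of $\widetilde N_n$, which is a direct summand, so it lifts to a contraction $\widetilde v_n\in\widetilde N_n$. Choose $a_n\in\CC[P_n]$ with image $g_n\widetilde v_n^{\,*}$. Then
$$\tau_1(a_n\delta_n)\to1\;,\qquad\tau_i(a_n\delta_n)\to0\quad\text{for }i\ge2.$$

Every braid in the coset $P_n\delta_n$ closes to a knot. So the assumed relation gives
$$\sum_i\alpha_i\,(d_i/d_1)^n\,\tau_i(a_n\delta_n)=0.$$
Letting $n\to\infty$ gives $\alpha_1=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of \Cref{Thm: quandles}]
On knots, $\col_Q$ is the sum of the invariants of the constituents of $Q$. Equivalent pairs have the same invariant, so (1) follows from \Cref{Thm: independence}. Statement (2) follows from \Cref{Lma: quandle object} and \Cref{Prp: reconstruction}.
\end{proof}

\begin{corollary}
Let $(\C,X)$ be a primitive pair. Then $J_X$ distinguishes some knot from its reverse iff no braided autoequivalence of $\C$ carries $X$ to $X^*$.
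\end{corollary}
\begin{proof}
The pair $(\C,X^*)$ is primitive, and $J_{X^*}(K)$ is the value of $J_X$ on the reverse of $K$. Apply \Cref{Thm: independence}.
\end{proof}

\begin{remark}
Positivity of the trace is used throughout sections $3$ and $5$. We make no claim about non-unitary categories.
\end{remark}

\section{Examples and Computations}

\subsection{Faithful Connected Quandles}

\begin{theorem}\label{Thm: faithful}
Let $Q$ be a faithful connected finite quandle and let $R$ be a finite quandle. Then the three conditions of \Cref{Thm: intro} are equivalent, and they imply that $R$ is faithful and connected.
\end{theorem}
\begin{proof}
Clearly $(3)\Rightarrow(2)\Rightarrow(1)$. Assume (1). By \Cref{Lma: quandle object}, the only constituent of $Q$ is $(\Z(\Inn Q),\CC Q)$. By \Cref{Thm: quandles} this is also the only constituent of $R$. So $\CC R$ is simple, by \Cref{Prp: constituents}. Hence $R$ is faithful and connected, and its constituent is $(\Z(\Inn R),\CC R)$. This gives (3).
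\end{proof}

\begin{example}
For general quandles, links see more than knots. Let $Q$ be the trivial quandle on three elements. Let $R=\{x,x',y\}$, where $\varphi_y$ exchanges $x$ and $x'$, and $\varphi_x=\varphi_{x'}=1$. In both quandles every coloring of a knot is constant, so $\col_Q=\col_R=3$ on knots. On the Hopf link the values are $9$ and $5$.
\end{example}

\subsection{Groups without Abelian Normal Subgroups}

\begin{proposition}\label{Prp: rigid}
Let $Q$ be faithful and connected, and suppose that $\Inn Q$ has no nontrivial abelian normal subgroup. If a finite quandle $R$ satisfies $\col_R=\col_Q$ on all knots, then $R\cong Q$.
\end{proposition}
\begin{proof}
Let $G=\Inn Q$ and $H=\Inn R$. By \Cref{Thm: faithful}, $R$ is faithful and connected, and there is a braided equivalence $\Psi\colon\Z(H)\to\Z(G)$ with $\Psi(\CC R)\cong\CC Q$. In particular $|H|=|G|$.

If two objects of $\Z(G)$ centralize each other, then the degrees occurring in one commute with those occurring in the other. So the degrees occurring in $\Psi(\Rep H)$ generate an abelian normal subgroup of $G$, which must be trivial. Comparing dimensions, $\Psi(\Rep H)=\Rep G$. By Tannaka duality this restriction of $\Psi$ is induced by an isomorphism of groups, which we use to identify $H$ with $G$.

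For $U\in\Rep G$ with character $\chi$, we have
$$\sum_{x\in Q}\chi(\varphi_x)=\Tr(D_{\CC Q,U})=\Tr(D_{\CC R,U})=\sum_{x\in R}\chi(\varphi_x).$$
So the conjugacy classes $\varphi(Q)$ and $\varphi(R)$ coincide. Both quandles are faithful, hence both are isomorphic to this class.
\end{proof}

\begin{corollary}
Let $Q$ be a nontrivial conjugacy class in a finite non-abelian simple group $G$. Then $Q$ is determined among finite quandles by its knot colorings. Moreover, $\col_Q$ distinguishes some knot from its reverse iff no automorphism of $G$ carries $Q$ to $Q^{-1}$. The same holds for mirror images.
\end{corollary}
\begin{proof}
The quandle $Q$ is faithful and connected, with $\Inn Q=G$. The number of $Q$-colorings of the reverse of $K$, or of its mirror image, is $\col_{Q^*}(K)$. The dual $Q^*$ is isomorphic to the class $Q^{-1}$. An isomorphism of quandles $Q\to Q^{-1}$ induces an automorphism of $G$ that extends it. Now apply \Cref{Prp: rigid}.
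\end{proof}

For earlier work on detecting non-invertibility with finite groups, see \cite{Ku}.

\subsection{Alexander Quandles}

Let $\Lambda=\ZZ[t^{\pm1}]$. A finite $\Lambda$-module $M$ is a quandle under
$$\varphi_x(y)=ty+(1-t)x.$$
It is connected iff $1-t$ is invertible on $M$. In that case it is faithful, and $\Inn M=M\rtimes\langle t\rangle$, where $\langle t\rangle$ is the group of automorphisms of $M$ generated by $t$.

The dual quandle $M^*$ is the same abelian group with $t$ replaced by $t^{-1}$. We also need the character module
$$M^\dagger=\Hom(M,\CC^\times)\;,\qquad(t\chi)(x)=\chi(t^{-1}x).$$

\begin{theorem}\label{Thm: Alexander}
Let $M$ and $N$ be finite connected Alexander quandles. Then $\col_M=\col_N$ on all knots iff
$$M\oplus M^\dagger\cong N\oplus N^\dagger$$
as $\Lambda$-modules.
\end{theorem}
\begin{proof}
The Alexander module of a knot $K$ has a square presentation matrix $P(t)=tA-A^T$, with $A$ a Seifert matrix of some size $r$. Accordingly
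$$\col_M(K)=|M|\cdot\big|\ker\big(P(t)\colon M^r\to M^r\big)\big|.$$
The Pontryagin dual of this map is $P(t^{-1})^T=-t^{-1}P(t)$, acting on $(M^\dagger)^r$. An endomorphism of a finite abelian group and its dual have kernels of equal size. So $\col_M=\col_{M^\dagger}$ on knots.

Suppose $M\oplus M^\dagger\cong N\oplus N^\dagger$. By the Krull--Schmidt theorem, $N$ is obtained from $M$ by applying $\dagger$ to some of its indecomposable summands. Coloring numbers are multiplicative in direct sums, so $\col_M=\col_N$.

For the converse, by \Cref{Thm: faithful} it suffices to recover the module $M\oplus M^\dagger$ from the pair $(\Z(G),\CC M)$, where $G=\Inn M$. The center of $G$ is trivial and its commutator subgroup is $M$. So the invertible objects of $\Z(G)$ are the characters of $G/M=\langle t\rangle$, and they span the subcategory $\Rep\langle t\rangle$. The element $t$ is recovered from $\CC M$, since the double braiding of $\CC M$ with a character $\chi$ is the scalar $\chi(t)$.

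The objects that centralize $\Rep\langle t\rangle$ are those whose degrees lie in $M$. They form the equivariantization of $\Z(M)$ under $\langle t\rangle$. De-equivariantization is inverse to equivariantization \cite[\S4]{DGNO}, so we recover $\Z(M)$ together with the action of $t$. Its simple objects form the group $M\oplus M^\dagger$, with the stated action of $t$.
\end{proof}

\begin{example}
Let $\mathfrak m=(5,t-2)\subseteq\Lambda$ and $M=\Lambda/\mathfrak m^2$. This is a connected Alexander quandle of order $125$.

The modules $M^\dagger$ and $M^*$ are supported at the maximal ideal $(5,t-3)\neq\mathfrak m$. So the $\mathfrak m$-primary part of $M\oplus M^\dagger$ is $M$, which is cyclic. The $\mathfrak m$-primary part of $M^*\oplus(M^*)^\dagger$ is $(M^*)^\dagger$. This module needs two generators, because the socle $\mathfrak m/\mathfrak m^2$ of $M$ has dimension $2$.

By \Cref{Thm: Alexander}, there is a knot $K$ with
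$$\col_M(K)\ne\col_{M^*}(K).$$
So the conjecture of \cite{CESY}, that every Alexander quandle has the same coloring numbers as its dual, is false. It becomes true when $M^*$ is replaced by $M^\dagger$.
\end{example}

\begin{thebibliography}{BDGRTW}

\bibitem[AW]{AW} R. Ahlswede and A. Winter, \emph{Strong converse for identification via quantum channels}, IEEE Trans. Inform. Theory 48 (2002).

\bibitem[BDGRTW]{BDGRTW} P. Bonderson, C. Delaney, C. Galindo, E. Rowell, A. Tran and Z. Wang, \emph{On invariants of modular categories beyond modular data}, J. Pure Appl. Algebra 223 (2019).

\bibitem[BSS]{BSS} P. Bonderson, K. Shtengel and J. K. Slingerland, \emph{Decoherence of anyonic charge in interferometry measurements}, Phys. Rev. Lett. 98 (2007).

\bibitem[Br]{Br} A. Brugui\`eres, \emph{Cat\'egories pr\'emodulaires, modularisations et invariants des vari\'et\'es de dimension 3}, Math. Ann. 316 (2000).

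\bibitem[CESY]{CESY} W. E. Clark, M. Elhamdadi, M. Saito and T. Yeatman, \emph{Quandle colorings of knots and applications}, J. Knot Theory Ramifications 23 (2014).

\bibitem[CL]{CL} R. Conti and G. Lechner, \emph{Yang--Baxter endomorphisms}, J. London Math. Soc. 103 (2021).

\bibitem[DT]{DT} C. Delaney and A. Tran, \emph{A systematic search of knot and link invariants beyond modular data}, preprint (2018).

\bibitem[DM]{DM} P. Deligne and J. S. Milne, \emph{Tannakian categories}, in Lecture Notes in Mathematics 900, Springer, 1982.

\bibitem[DGNO]{DGNO} V. Drinfeld, S. Gelaki, D. Nikshych and V. Ostrik, \emph{On braided fusion categories I}, Selecta Math. 16 (2010).

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor Categories}, American Mathematical Society, 2015.

\bibitem[FR]{FR} R. Fenn and C. Rourke, \emph{Racks and links in codimension two}, J. Knot Theory Ramifications 1 (1992).

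\bibitem[Jon]{Jones} V. F. R. Jones, \emph{Hecke algebra representations of braid groups and link polynomials}, Ann. of Math. 126 (1987).

\bibitem[Joy]{Joyce} D. Joyce, \emph{A classifying invariant of knots, the knot quandle}, J. Pure Appl. Algebra 23 (1982).

\bibitem[Ku]{Ku} G. Kuperberg, \emph{Detecting knot invertibility}, J. Knot Theory Ramifications 5 (1996).

\bibitem[MS]{MS} M. Mignard and P. Schauenburg, \emph{Modular categories are not determined by their modular data}, Lett. Math. Phys. 111 (2021).

\bibitem[M1]{M1} M. M\"uger, \emph{Galois theory for braided tensor categories and the modular closure}, Adv. Math. 150 (2000).

\bibitem[M2]{M2} M. M\"uger, \emph{On the structure of modular categories}, Proc. London Math. Soc. 87 (2003).

\bibitem[Tu]{Tu} V. Turaev, \emph{Quantum Invariants of Knots and 3-Manifolds}, de Gruyter, 1994.

\end{thebibliography}

\end{document}
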